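\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumptions}[theorem]{List of noise assumptions}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\textup{Tr}}
\newcommand{\Op}{\textup{Op}}
\newcommand{\ii}{\textup{i}}
\newcommand{\q}{\mathfrak q}
\newcommand{\D}{\mathcal D}

\title{Energy growth for a quantum particle on a compact manifold\\ under Markovian forcing of arbitrary strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
I consider the Schr\"odinger equation on a compact manifold with a potential driven by a stationary Markov process. Erdo\u{g}an, Killip, and Schlag proved that the $H^s$ norm grows as $t^{\frac s4}$ on the circle when the potential is an even trigonometric polynomial and the coupling is small. I prove this law at every coupling strength and in every dimension. It holds on $\T^d$ for every smooth forcing that depends on all $d$ directions, on negatively curved surfaces for every nonconstant forcing, and on an arbitrary closed manifold for a generic forcing. On the circle, and when the geodesic flow is ergodic, I also find the limiting distribution of the energy and the exact constant in the growth law.
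\end{abstract}

\section{Introduction}

A confined quantum particle can absorb energy from a time-dependent potential, and the Sobolev norms of its wave function record how quickly this happens. The rate depends on the regularity of the forcing in time. On a torus, a potential with bounded derivatives of all orders in time and space produces growth slower than every power~\cite{Bourgain}. At the other extreme, a homogeneous white-noise potential heats a particle at a constant rate; see, e.g.,~\cite{HKOS}. Between these lies forcing by a Markov process with a finite correlation time, such as a random telegraph signal. For that case, Erdo\u{g}an, Killip, and Schlag~\cite{EKS} found the law
$$\E\|\psi_t\|_{H^s}^2\asymp t^{\frac s2}.$$
Their theorem concerns the circle, an even trigonometric polynomial as the potential, and a sufficiently small coupling constant. It leaves open whether the law survives at arbitrary coupling, and whether it holds in higher dimensions, where the mean level spacing no longer grows with the energy.

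This article answers both questions affirmatively. The strategy comes from Clark's study~\cite{Clark} of a randomly kicked particle in a Dirac comb. Clark measures the state with the full Hamiltonian, potential included, so that only the noise can change the measured quantity. The resulting estimates show that the particle is usually at high energy, where the fast motion can be averaged. I follow the same plan with the instantaneous Hamiltonian. The small parameter is the wavelength $t^{-\frac14}$ that the dynamics itself produces, and the coupling constant is never expanded.

Section~\ref{SecResults} states the results and discusses their background. Section~\ref{SecOverview} derives the theorems from three estimates. These are proved in Sect.~\ref{SecEnergy}, which concerns the energy, Sect.~\ref{SecDecay}, which concerns the spreading of the state, and Sect.~\ref{SecLimit}, which identifies the limiting diffusion.

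\section{Results and discussion}\label{SecResults}

\subsection{The model and the main results}

Let $M$ be a compact connected Riemannian manifold of dimension $d\geq1$ without boundary. Let $\omega_t$ be a stationary, jointly measurable Markov process with invariant probability measure $\pi$ and generator $Q$ on $L^2(\pi)$. The wave function evolves according to
\begin{align}\label{Model}
\ii\partial_t\psi_t=\Big(-\Delta+V_0(x)+\sum_{j=1}^nX_j(\omega_t)V_j(x)\Big)\psi_t ,
\end{align}
where $V_0,\dots,V_n\in C^\infty(M)$ are real and of any size. The initial state $\psi_0\in C^\infty(M)$ is deterministic and has norm one. I write $\|\psi\|_{H^s}=\|(1-\Delta)^{\frac s2}\psi\|$.

Define $\q(f,g)=-\langle Qf,g\rangle_{L^2(\pi)}$ and $\q(f)=\textup{Re}\,\q(f,f)$.

\begin{assumptions}\label{Assumptions}\text{ }
\begin{enumerate}
\item There are $\gamma,C>0$ with $\q(f)\geq\gamma\,\textup{Var}_\pi(f)$ and $|\q(f,g)|\leq C\q(f)^{\frac12}\q(g)^{\frac12}$. The domain of the closure of $\q$ is denoted by $\mathcal Q$.
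\item The $X_j$ are real and bounded, multiplication by $X_j$ is bounded on $\mathcal Q$, and $1,X_1,\dots,X_n$ are linearly independent in $L^2(\pi)$.
\end{enumerate}
\end{assumptions}

Linear independence is only a normalization. The other conditions hold for every irreducible finite-state chain, reversible or not. They also hold for Brownian motion on a compact connected manifold when the $X_j$ are Lipschitz.

Call a nonconstant geodesic \textit{observable} if the only Jacobi field $J$ along it satisfying
$$dV_j\big(J(r)\big)=0\qquad\text{for all } r\in\R\text{ and } 1\leq j\leq n$$
is $J=0$. Jacobi fields tangent to the geodesic are included in this definition.

\begin{theorem}[Main result]\label{Main}
Assume List~\ref{Assumptions} and one of the following conditions:
\begin{enumerate}[(a)]
\item Every geodesic is observable.
\item $M=\T^d=\R^d/2\pi\Z^d$, and no vector $e\neq0$ satisfies $e\cdot\nabla V_j\equiv0$ for all $j\geq1$.
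\item $M$ is a surface of negative curvature, and $V_j$ is nonconstant for some $j\geq 1$.
\end{enumerate}
Then for each $\psi_0$ and $s>0$, there are $c,C>0$ such that for all $t\geq0$ and $\epsilon>0$,
$$c(1+t)^{\frac s2}\leq\E\|\psi_t\|_{H^s}^2\leq C(1+t)^{\frac s2},\qquad\quad \mathbb P\big[\|\psi_t\|_{H^s}\leq\epsilon t^{\frac s4}\big]\leq C\epsilon^{\frac d{2s}}.$$
\end{theorem}

Condition (a) holds if $(V_1,\dots,V_n)$ is an immersion, and it holds on a circle if one of these functions is nonconstant. On every $M$, it holds with $n=1$ for an open dense set of $V_1\in C^\infty(M)$; see Lem.~\ref{Geometry}.

Define the constant
$$D=\sum_{j,l=1}^n\q(X_j,X_l)\,\textup{Cov}_M(V_j,V_l),$$
where the covariance refers to normalized volume. It is positive under any of (a)--(c).

\begin{theorem}[Limit law for the energy]\label{Law}
In the setting of Thm.~\ref{Main}, suppose that $d=1$ or that the geodesic flow is ergodic, as it is in case (c). As $t\rightarrow\infty$, the probability measures $A\mapsto\E\|1_A(-t^{-\frac12}\Delta)\psi_t\|^2$ converge weakly to the law with density
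$$\frac{2}{(4D)^{\frac d4}\,\Gamma(\frac d4)}\,E^{\frac d2-1}e^{-\frac{E^2}{4D}},\qquad E>0.$$
Moreover, for every $s>0$,
$$\lim_{t\rightarrow\infty}t^{-\frac s2}\,\E\|\psi_t\|_{H^s}^2=(4D)^{\frac s2}\,\frac{\Gamma(\frac d4+\frac s2)}{\Gamma(\frac d4)}.$$
\end{theorem}

\subsection{Discussion and background}

\subsubsection{Earlier work}

The closest earlier result is~\cite{EKS}. Before it, Bourgain~\cite{Bourgain} had constructed a random potential on the circle for which Sobolev norms grow. Nersesyan~\cite{Nersesyan} used control theory to prove, in any dimension, that suitable random forcing makes the Sobolev norms almost surely unbounded; that argument gives no rate. The recent preprint~\cite{HSS} also treats random potentials and reviews this literature. I know of no earlier matching bounds for~(\ref{Model}) with $d\geq2$ or at large coupling.

The equation for the conditioned density matrix used below is due to Pillet~\cite{Pillet}. Gap and sector conditions like (1) of List~\ref{Assumptions} were used by Kang and Schenker~\cite{KS} to prove spatial diffusion on a lattice.

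\subsubsection{The role of the energy}

In~\cite{Clark}, the energy and its square root are operator-valued submartingales. That property fails here, because the drift $\sum_j(QX_j)V_j$ of the instantaneous energy has no sign. The drift does have mean zero in the noise variable, however. It can therefore be absorbed by the dissipation if moments of the energy are taken in Hilbert--Schmidt norm. The resulting estimate resembles the weighted $L^2$ bounds for heat kernels~\cite{Davies}.

Clark uses submartingale upcrossings to show that low energies are rarely occupied. I replace this step by a decay estimate of Nash's type~\cite{Nash}; for a quantum Nash inequality on flat phase space, see~\cite{DPR}. The proof is by contradiction with a semi-classical measure, a method familiar from control theory. It uses the control inequalities of Anantharaman and Maci\`a~\cite{AM} in case (b) and of Dyatlov, Jin, and Nonnenmacher~\cite{DJN} in case (c).

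\subsubsection{Heuristics for the exponent}

The power spectrum of a telegraph signal decays as $\Omega^{-2}$. By the golden rule, a transition that changes the energy by a large amount $\Omega$ has rate proportional to $\Omega^{-2}$ times a squared matrix element. The variance of the energy thus grows at a rate that does not depend on the energy. Since the density of states is proportional to $E^{\frac d2-1}$ and is stationary, the natural generator is $DE^{1-\frac d2}\partial_EE^{\frac d2-1}\partial_E$. Theorem~\ref{Law} gives the law of this Bessel process started at zero. The reduction to an energy variable is of Freidlin--Wentzell type~\cite{FW}, as in~\cite{Clark}. Similar equations are used for slowly driven chaotic systems~\cite{Jarzynski}.

\subsubsection{Remaining questions}

I do not treat forcings outside (a)--(c), manifolds with boundary, or unbounded $X_j$. I also do not prove a limit law on $\T^d$ for $d\geq2$, where the free motion has conserved quantities other than the energy.

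\section{Overview for the proofs of Theorems~\ref{Main} and~\ref{Law}}\label{SecOverview}

After changing $V_0$ and taking linear combinations of $V_1,\dots,V_n$, I can assume that the $X_j$ are orthonormal with mean zero. Adding constants to the $V_j$ changes $\psi_t$ only by a phase. Hence I can also assume that $\int_MV_j=0$ for $j\geq1$ and that
$$H:=-\Delta+V_0\geq1,\qquad H_\omega:=H+W(\omega)\geq1,\qquad\text{where } W(\omega):=\sum_jX_j(\omega)V_j .$$
These changes preserve (a)--(c) and $D$. Define
$$\rho_t(\omega)=\E\big[\,|\psi_t\rangle\langle\psi_t|\ \big|\ \omega_t=\omega\big],\qquad\sigma_t=\int d\pi\,\rho_t .$$
Then $\sigma_t\geq0$ and $\Tr[\sigma_t]=1$. Appendix~\ref{AppPillet} derives the equation
\begin{align}\label{Pillet}
\partial_t\rho_t=-\ii[H_\omega,\rho_t]+Q^*\rho_t
\end{align}
and the regularity needed for the calculations below.

The symbol $\|\cdot\|_2$ denotes the Hilbert--Schmidt norm, followed by the $L^2(\pi)$ norm when the operator depends on $\omega$. The form $\q$ extends to operator-valued functions by summing over matrix elements, and the inequalities in List~\ref{Assumptions} extend with it. Set
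$$N_m(t)=\|H^m\rho_t\|_2^2,\qquad\D_m(t)=\q(H^m\rho_t).$$

\begin{lemma}[Energy estimates]\label{Energy}\text{ }
\begin{enumerate}
\item $N_0'=-2\D_0$ and $\|\rho_t-\sigma_t\|_2^2\leq\gamma^{-1}\D_0(t)$.
\item Let $m>\frac d4$ be an integer and $K\geq1$. If $N_0(t)\leq K(1+t)^{-\frac d4}$ on $[0,t_*]$, then on the same interval
$$N_m(t)+\int_0^tdu\,\D_m(u)\leq C_mK(1+t)^{m-\frac d4},$$
where $C_m$ does not depend on $K$ or $t_*$.
\end{enumerate}
\end{lemma}

\begin{proposition}[Spreading]\label{Decay}
Under the hypotheses of Thm.~\ref{Main}, $N_0(t)\leq C(1+t)^{-\frac d4}$.
\end{proposition}

\begin{proposition}[Limiting moments]\label{Moments}
Under the hypotheses of Thm.~\ref{Law}, for every integer $l\geq1$,
$$\lim_{t\rightarrow\infty}t^{-l}\,\Tr[\Delta^{2l}\sigma_t]=(4D)^l\,\frac{\Gamma(\frac d4+l)}{\Gamma(\frac d4)}.$$
\end{proposition}

By Weyl's law, $H$ has at most $CE^{\frac d2}$ eigenvalues in $[0,E]$, and so
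\begin{align}\label{Weyl}
\|(1+h^2H)^{-m}\|_2\leq C_mh^{-\frac d2},\qquad m>\tfrac d4,\quad0<h\leq1 .
\end{align}

\begin{proof}[Proof of Thm.~\ref{Main}]
Let $h=(1+t)^{-\frac14}$. Proposition~\ref{Decay} and Lem.~\ref{Energy} give $\|(1+h^2H)^m\sigma_t\|_2\leq C_mh^{\frac d2}$ for all $m$. Take $m>s+\frac d4$. By the Cauchy--Schwarz inequality and~(\ref{Weyl}), $\Tr[(1+h^2H)^s\sigma_t]\leq C$. The upper bound follows, since the norms $\|\psi\|_{H^s}$ and $\|H^{\frac s2}\psi\|$ are equivalent.

Similarly, for every $E>0$,
$$\E\|1_{[0,E]}(H)\psi_t\|^2\leq\|1_{[0,E]}(H)\|_2\,\|\sigma_t\|_2\leq C(h^2E)^{\frac d4}.$$
If $\|\psi_t\|_{H^s}\leq\epsilon t^{\frac s4}$, then $\|1_{[0,E]}(H)\psi_t\|^2\geq\frac12$ for $E=C'\epsilon^{\frac2s}t^{\frac12}$. Markov's inequality now gives the probability bound. That bound with a small fixed $\epsilon$, together with $\|\psi_t\|_{H^s}\geq1$, gives the lower bound for the expectation.
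\end{proof}

\begin{proof}[Proof of Thm.~\ref{Law}]
By Prop.~\ref{Moments}, the moments of $(4Dt)^{-1}\Delta^2$ in the state $\sigma_t$ converge to those of the gamma distribution with shape $\frac d4$. That distribution is determined by its moments, which proves the weak convergence. The bounds on higher moments give the uniform integrability needed for the second statement.
\end{proof}

\section{Estimates related to energy}\label{SecEnergy}

\begin{proof}[Proof of Lem.~\ref{Energy}]\text{ }

\noindent Part (1): The commutator in~(\ref{Pillet}) preserves the Hilbert--Schmidt norm, which gives the identity. The inequality is the gap condition.

\medskip
\noindent Part (2): The commutator also preserves $\|H_\omega^m\rho\|_2$. This is the reason for using the instantaneous Hamiltonian as the weight. Therefore
\begin{align*}
\frac12\frac d{dt}\|H_\omega^m\rho_t\|_2^2=-\textup{Re}\,\q(H_\omega^{2m}\rho_t,\rho_t)=-\D_m-\textup{Re}\,\q\big(R_\omega H^{m-1}\rho_t,\,H^m\rho_t\big),
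\end{align*}
where $R_\omega=H^{-m}(H_\omega^{2m}-H^{2m})H^{1-m}$. The middle factor is a differential operator of order at most $4m-2$. Thus $R_\omega$ is a polynomial in the $X_j$ with bounded operators as coefficients. By List~\ref{Assumptions}, the last term above is at most
$$C(\D_{m-1}+N_{m-1})^{\frac12}\D_m^{\frac12}$$
in absolute value. The spectral theorem gives $\D_{m-1}\leq\epsilon\D_m+C_\epsilon\D_0$ for every $\epsilon>0$.

Define $L_m=\|H_\omega^m\rho_t\|_2^2+cN_0$. Elliptic regularity shows that $L_m$ is comparable to $N_m$. For $c$ large enough, Part (1) and H\"older's inequality give
\begin{align}\label{Gaffney}
L_m'+\D_m\leq CN_{m-1}\leq CL_m^{1-\frac1m}N_0^{\frac1m}.
\end{align}
Since $m>\frac d4$, it follows that
$$L_m(t)^{\frac1m}\leq C+C\int_0^tdu\,N_0(u)^{\frac1m}\leq CK^{\frac1m}(1+t)^{1-\frac d{4m}}.$$
This is the bound for $N_m$. Inserting it in~(\ref{Gaffney}) and integrating gives the bound for $\D_m$.
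\end{proof}

The dissipation $\D_0$ directly controls only $\rho_t-\sigma_t$. The next lemma converts it into information about $\sigma_t$. Define
$$\alpha_u(B)=e^{\ii uH}Be^{-\ii uH},\qquad G_{j,u}=\int_0^udv\,\alpha_v(V_j).$$

\begin{lemma}\label{Commutator}
For each $S>0$, there is a $C_S$ such that for $|u|\leq S\leq T$ and $1\leq j\leq n$,
$$\int_{2T}^{3T}dt\,\Big(\|\alpha_u(\sigma_{t+u})-\sigma_t\|_2^2+\big\|[G_{j,u},\sigma_t]\big\|_2^2\Big)\leq C_SN_0(T).$$
\end{lemma}

\begin{proof}
Let $\eta_{j,t}=\int d\pi\,X_j\rho_t$, so that $\|\eta_{j,t}\|_2\leq C\D_0(t)^{\frac12}$. Integrating~(\ref{Pillet}) against $1$ and against $X_j$ gives
\begin{align*}
\partial_t\sigma+\ii[H,\sigma]&=-\ii\sum_j[V_j,\eta_j],\\
\partial_t\eta_j+\ii[H,\eta_j]+\ii[V_j,\sigma]&=-\ii\int d\pi\,X_j[W,\rho-\sigma]-\q(X_j,\rho).
\end{align*}
Both right sides have Hilbert--Schmidt norm at most $C\D_0^{\frac12}$. Put $\delta_t=\int_{t-S}^{t+S}dv\,\D_0(v)^{\frac12}$. The first equation gives $\|\alpha_u(\sigma_{t+u})-\sigma_t\|_2\leq C\delta_t$. Using this in the second equation, I obtain
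\begin{align*}
\alpha_u(\eta_{j,t+u})-\eta_{j,t}=-\ii\int_0^udv\,\big[\alpha_v(V_j),\alpha_v(\sigma_{t+v})\big]+O(\delta_t)=-\ii[G_{j,u},\sigma_t]+O(\delta_t).
\end{align*}
Hence the integral in the lemma is at most $C_S\int_T^{4T}dt\,\D_0(t)$. Part (1) of Lem.~\ref{Energy} completes the proof.
\end{proof}

\section{The spreading of the state}\label{SecDecay}

\subsection{Semi-classical preliminaries}

I use the standard semi-classical calculus on a compact manifold~\cite{Zworski}. Let $p(x,\xi)=|\xi|^2$, let $\phi_r$ be its Hamiltonian flow on $T^*M$, and let $dz$ be Liouville measure. For $b,c\in C_c^\infty(T^*M)$, the quantizations with parameter $h$ satisfy
$$\Op(b)\Op(c)=\Op(bc)+O(h),\qquad\frac\ii h[\Op(b),\Op(c)]=\Op(\{b,c\})+O(h),$$
where $\{b,c\}=\partial_\xi b\cdot\partial_xc-\partial_xb\cdot\partial_\xi c$. As $h\rightarrow0$, also
$$\limsup\|\Op(b)\|\leq\sup|b|,\qquad(2\pi h)^d\|\Op(b)\|_2^2\longrightarrow\int dz\,|b|^2.$$
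For $\beta\in C_c^\infty(\R)$, the operator $\beta(h^2H)$ is pseudodifferential with principal symbol $\beta(p)$.

For fixed $r\in\R$, define the bounded self-adjoint operator and the function
$$A_{j,r}=h^{-1}G_{j,hr},\qquad g_{j,r}=\int_0^rdv\,V_j\circ\phi_v .$$
Given $b$, choose a real $\beta$ equal to one near $p(\textup{supp}\,b)$, and put $\hat A_{j,r}=\beta(h^2H)A_{j,r}\beta(h^2H)$. The cutoff commutes with $e^{\ii uH}$. Egorov's theorem therefore shows that $\hat A_{j,r}$ is pseudodifferential with principal symbol $\beta(p)^2g_{j,r}$, and that $(A_{j,r}-\hat A_{j,r})\Op(b)=O(h^\infty)$. The same holds with the factors in the other order. In particular,
\begin{align}\label{Egorov}
\frac\ii h[A_{j,r},\Op(b)]=\Op(\{g_{j,r},b\})+O(h).
\end{align}

Let $\mathcal O$ be the set of nonzero covectors whose geodesics are observable. Tangent vectors to $T^*M$ at a nonzero covector $z$ correspond bijectively to Jacobi fields along its geodesic. Hence $z\in\mathcal O$ exactly when the differentials at $z$ of the functions $V_j\circ\phi_r$ span $T_z^*(T^*M)$. The differentials of the $g_{j,r}$ have the same span. The set $\mathcal O$ is open and conic.

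The following lemma collects known control inequalities. Appendix~\ref{AppControl} derives this form of them from the literature.

\begin{lemma}\label{Control}\text{ }
\begin{enumerate}
\item Let $B$ be multiplication by $\chi\in C^\infty(M)$, $\chi\not\equiv0$. Suppose that every geodesic meets $\{\chi\neq0\}$, or that $M=\T^d$, or that $M$ is a negatively curved surface. There are $S,C>0$ such that for all $f\in L^2(M)$,
\begin{align}\label{Obs}
\|f\|^2\leq C\int_0^Sdu\,\|Be^{-\ii uH}f\|^2.
\end{align}
\item On a negatively curved surface, let $B$ be a classical pseudodifferential operator of order zero whose principal symbol is not identically zero. There are $S,C,E_1$ such that~(\ref{Obs}) holds for $f$ in the range of $1_{[E_1,\infty)}(H)$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Proposition~\ref{Decay}}

Suppose that $(1+t)^{\frac d4}N_0(t)$ is unbounded. I will construct a probability measure $\mu$ on $T^*M$ in (i), and show in (ii)--(iv) that it vanishes.

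\medskip
\noindent(i). \textit{Construction of the measure.} There is a sequence $T\rightarrow\infty$ such that the maximum $K$ of $(1+t)^{\frac d4}N_0(t)$ over $[0,4T]$ is attained at $4T$, and $K\rightarrow\infty$. Set
$$h=T^{-\frac14},\qquad\|B\|_T^2=\frac1T\int_{2T}^{3T}dt\,\|B_t\|_2^2,\qquad a=\|\sigma\|_T .$$
Constants below are independent of $T$. Since $N_0$ is nonincreasing, $N_0(t)\asymp Kh^d$ throughout $[T,4T]$. By Part (1) of Lem.~\ref{Energy}, $\|\rho-\sigma\|_T^2\leq CT^{-1}N_0(T)$. It follows that
\begin{align}\label{Size}
a^2\asymp N_0(T)\asymp Kh^d,\qquad\text{and so}\qquad h^{\frac d2}=o(a).
\end{align}
Lemma~\ref{Commutator} now gives, for fixed $S$ and $r$,
\begin{align}\label{Small}
\sup_{|u|\leq S}\|\alpha_u(\sigma_{\cdot+u})-\sigma\|_T\leq Ch^2a,\qquad\big\|[A_{j,r},\sigma]\big\|_T\leq Cha .
\end{align}

Define a state by
$$\mu_T(B)=\frac1{a^2T}\int_{2T}^{3T}dt\,\Tr[\sigma_t^2B].$$
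For an integer $m>\frac d4$, Part (2) of Lem.~\ref{Energy} and~(\ref{Size}) give $\mu_T\big((h^2H)^{2m}\big)\leq C$. Thus no mass escapes to $p=\infty$. Along a subsequence, there is a probability measure $\mu$ on $T^*M$ such that $\mu_T(\Op(b))\rightarrow\int d\mu\,b$ for all $b\in C_c^\infty(T^*M)$. By inserting an energy cutoff, the convergence extends to the bounded symbols used in (iv).

\medskip
\noindent(ii). \textit{The measure vanishes on $\mathcal O$.} Fix $z\in\mathcal O$. Among the $g_{j,r}$, choose functions $g=(g_1,\dots,g_{2d})$ that form coordinates on a neighborhood of $z$ lying over a chart of $M$. Let $A_l,\hat A_l$ be the corresponding operators. Take a real $b$ supported in this neighborhood with $b(z)\neq0$. Let $B$ be a self-adjoint quantization of $b$ whose kernel is supported in the chart, and set $\theta_t=B\sigma_tB$. By~(\ref{Egorov}),
$$[\hat A_l,\theta_t]=B[A_l,\sigma_t]B+O(h\|\sigma_t\|_2)$$
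in Hilbert--Schmidt norm. Hence $\|[\hat A_l,\theta]\|_T\leq Cha$ by~(\ref{Small}).

I transfer this bound to position and momentum. Identify half-densities supported in the chart with elements of $L^2(\R^d)$, and let $Y$ be one of the operators $x_k$, $-\ii h\partial_k$. Choose a real $F\in C_c^\infty(\R^{2d})$ such that $F\circ g$ equals the symbol of $Y$ on $\textup{supp}\,b$. Write $F(g)=\int dy\,\hat F(y)e^{\ii y\cdot g}$, and define the self-adjoint operator
$$F(\hat A)=\int_{\R^{2d}}dy\,\hat F(y)\,e^{\ii y\cdot\hat A}.$$
Duhamel's formula gives $\|[e^{\ii y\cdot\hat A},\theta_t]\|_2\leq\|[y\cdot\hat A,\theta_t]\|_2$, and so $\|[F(\hat A),\theta]\|_T\leq Cha$. Differentiating $e^{\ii(1-v)y\cdot\hat A}\Op(e^{\ii vy\cdot g}b)$ in $v\in[0,1]$ shows that
$$e^{\ii y\cdot\hat A}B=\Op(e^{\ii y\cdot g}b)+O\big(h(1+|y|)^C\big).$$
Therefore $F(\hat A)B=YB+O(h)$. This relation and its adjoint give
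\begin{align}\label{XP}
\big\|[Y,\theta]\big\|_T\leq Cha .
\end{align}

For $y=(y',y'')\in\R^{2d}$, let $\hat\theta_t(y)=\Tr\big[\theta_te^{\ii y'\cdot x+hy''\cdot\nabla}\big]$. This function is bounded by $\Tr[\theta_t]\leq C$. The Plancherel formula for Weyl operators gives
$$\|\theta_t\|_2^2=\Big(\frac h{2\pi}\Big)^d\int dy\,|\hat\theta_t|^2,\qquad\sum_Y\big\|[Y,\theta_t]\big\|_2^2=h^2\Big(\frac h{2\pi}\Big)^d\int dy\,|y|^2|\hat\theta_t|^2 .$$
Splitting the first integral at $|y|=\lambda$ and using~(\ref{XP}), I find
$$\|\theta\|_T\leq C\big(\lambda^dh^{\frac d2}+\lambda^{-1}a\big)$$
for every $\lambda>0$. By~(\ref{Size}), $\|\theta\|_T=o(a)$. Finally, the positivity of $\sigma_t$ gives
$$\Tr[\sigma_t^2B^2]\leq\|\sigma_t\|_2\,\big\|\sigma_t^{\frac12}B^2\sigma_t^{\frac12}\big\|_2=\|\sigma_t\|_2\,\|\theta_t\|_2 .$$
Thus $\mu_T(B^2)\rightarrow0$ and $\int d\mu\,b^2=0$. It follows that $\mu(\mathcal O)=0$.

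\medskip
\noindent(iii). \textit{Level sets crossed by the force.} I claim that for each real $f\in C^\infty(T^*M)$ and $j\geq1$,
\begin{align}\label{Transversal}
\{V_j,f\}=0\qquad\mu\text{-almost everywhere on }\{f=0\}.
\end{align}
By cyclicity of the trace and~(\ref{Small}), every bounded $B$ satisfies
$$\big|\mu_T\big(h^{-1}[A_{j,r},B]\big)\big|\leq\frac2{ha}\big\|[A_{j,r},\sigma]\big\|_T\,\|B\|\leq C\|B\| .$$
With~(\ref{Egorov}), this gives $|\int d\mu\,\{g_{j,r},b\}|\leq C\sup|b|$ for $b\in C_c^\infty(T^*M)$. Take $b=\epsilon\,c\,\Theta(f/\epsilon)$, where $c\in C_c^\infty(T^*M)$, $\Theta\in C_c^\infty(\R)$, and $\Theta'(0)=1$. Dominated convergence as $\epsilon\rightarrow0$ gives
$$\int_{\{f=0\}}d\mu\,c\,\{g_{j,r},f\}=0.$$
Dividing by $r$ and letting $r\rightarrow0$ proves~(\ref{Transversal}), since $c$ is arbitrary.

\medskip
\noindent(iv). \textit{The rest of phase space.} The first bound in~(\ref{Small}) and the inequality $\|\sigma_t\|_2\leq Ca$ for $t\geq T$ imply
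$$|\mu_T(\alpha_u(B))-\mu_T(B)|\leq Ch^2\|B\|,\qquad|u|\leq S .$$
Let $\Pi$ be a uniformly bounded family of self-adjoint operators with $\|[H,\Pi]\|\rightarrow0$. If~(\ref{Obs}) holds on the range of $\Pi$, then $\Pi^2\leq C\int_0^Sdu\,\Pi\,\alpha_u(B^*B)\,\Pi$. Hence
\begin{align}\label{Transfer}
\mu_T(\Pi^2)\leq CS\,\mu_T(\Pi B^*B\Pi)+o(1),
\end{align}
where $CS$ does not depend on $\Pi$.

First consider the zero section $Z_0$, and let $\chi=\sum_{j\geq1}|\nabla V_j|^2$. Applying~(\ref{Transversal}) to $f=\xi(\nabla V_j)$ shows that $\chi=0$ almost everywhere on $Z_0$. Part (1) of Lem.~\ref{Control} applies to $\chi$ in all three cases, because an observable geodesic must meet $\{\chi\neq0\}$. In~(\ref{Transfer}), take $\Pi=\beta(h^2H/\epsilon)$ for a real $\beta\in C_c^\infty(\R)$ with $\beta(0)=1$. Letting $T\rightarrow\infty$ and then $\epsilon\rightarrow0$ gives
$$\mu(Z_0)\leq C\int_{Z_0}d\mu\,\chi^2=0.$$
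In case (a), $T^*M=\mathcal O\cup Z_0$, and so $\mu=0$.

In case (b), Part (2) of Lem.~\ref{Geometry} shows that the complement of $\mathcal O$ is covered by the sets $Z_k=\{k\cdot\xi=0\}$ for $k\in\Z^d\setminus\{0\}$. Let $\chi=\sum_{j\geq1}(k\cdot\nabla V_j)^2$, which is not identically zero. By~(\ref{Transversal}) with $f=k\cdot\xi$, the function $\chi$ vanishes almost everywhere on $Z_k$. The operator $\Pi=\beta(-\ii hk\cdot\nabla/\epsilon)$ satisfies $[H,\Pi]=[V_0,\Pi]=O(h)$ for fixed $\epsilon$. The same two limits in~(\ref{Transfer}) give $\mu(Z_k)=0$. Hence $\mu=0$.

In case (c), $\mathcal O$ is nonempty by Part (3) of Lem.~\ref{Geometry}. Choose $B$ as in Part (2) of Lem.~\ref{Control} with principal symbol $b$ supported in $\mathcal O$. Let $\Pi=\beta(h^2H)$ for any real $\beta\in C_c^\infty(0,\infty)$. Then~(\ref{Transfer}) and (ii) give
$$\int d\mu\,\beta(p)^2\leq C\int d\mu\,|b|^2\beta(p)^2=0.$$
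Thus $\mu$ is carried by $Z_0$, and again $\mu=0$.

In every case this contradicts $\mu(T^*M)=1$. \qed

\section{The limiting diffusion for the energy}\label{SecLimit}

\begin{proof}[Proof of Prop.~\ref{Moments}]
Let $T\rightarrow\infty$ along any sequence, and set $h=T^{-\frac14}$, $t=\tau T$, and $\Lambda=1+h^2H$. It suffices to obtain the stated limit along a subsequence.

\medskip
\noindent(i). \textit{Weak limits.} Put $w_\tau=h^{-2}(\rho_{\tau T}-\sigma_{\tau T})$. For every compact interval $I\subset(0,\infty)$ and every $m$, Prop.~\ref{Decay} and Lem.~\ref{Energy} give
\begin{align}\label{Apriori}
\sup_{\tau\in I}\|\Lambda^m\rho_{\tau T}\|_2^2+\int_Id\tau\,\q(\Lambda^mw_\tau)\leq Ch^d .
\end{align}
If $P$ is a semi-classical operator of finite order with principal symbol $b$, then $|\Tr[PR]|\leq\|P\Lambda^{-m}\|_2\|\Lambda^mR\|_2$. For large $m$,
$$(2\pi h)^d\|P\Lambda^{-m}\|_2^2\longrightarrow\int dz\,|b|^2(1+p)^{-2m}.$$
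By weak compactness, there are a subsequence and functions $v_0(\tau,z)$, $v_1(\tau,z)$ such that for all such $P$,
$$\Tr[P\sigma_{\tau T}]\rightharpoonup\int dz\,b\,v_0,\qquad\Tr[Pw_\tau]\rightharpoonup\int dz\,b\,v_1$$
weakly in $L^2(I)$ for every $I$. Here $v_1$ takes values in the mean-zero part of $\mathcal Q$, and $(1+p)^mv_i\in L^2(I\times T^*M)$ for all $m$.

\medskip
\noindent(ii). \textit{Averaging over the fast motion.} For real $\varphi\in\mathcal Q$ and $B=\Op(b)$ with $b\in C_c^\infty(T^*M)$, equation~(\ref{Pillet}) gives
$$h^4\frac d{d\tau}\int d\pi\,\varphi\,\Tr[B\rho]=\int d\pi\,\varphi\,\Tr\big[\ii[H+W,B]\rho\big]-h^2\q\big(\varphi,\Tr[Bw]\big).$$
First take $\varphi=1$ and multiply by $h$. Then take $\varphi$ with mean zero and multiply by $h^{-1}$; in the term containing $H$, the operator $\rho$ can then be replaced by $h^2w$. The two limits are the distributional identities
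\begin{align}\label{Cell}
\{p,v_0\}=0,\qquad\{p,v_1\}+\{W,v_0\}=0 .
\end{align}

By ergodicity, every locally square integrable invariant function on $\{p>0\}$ is a function of $p$. For $d=1$, this holds on each of the two components of $\{p>0\}$; the following calculation is then made on each component and the results are added. Thus $v_0=U(\tau,p)$, and~(\ref{Cell}) becomes
\begin{align}\label{Cell2}
\{p,v_1\}=\{p,W\}\,U',
\end{align}
where $U'$ is the distributional derivative in the energy variable $E$.

This derivative is locally square integrable. To see this, choose a nonconstant $V_j$ and pair~(\ref{Cell2}) with $X_j\{p,V_j\}k(\tau,p)$, where $k$ is smooth and supported in a fixed compact subset of $(0,\infty)^2$. After integration by parts, the left side is $O(\|k\|_{L^2})$, since $\{p,k\}=0$. The right side is a positive constant times the pairing of $U'$ with $E^{\frac d2}k$.

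It follows that $v_1-WU'$ is invariant, and hence depends on $z$ only through $p$. Under the map $z\mapsto(x,p)$, Liouville measure becomes a multiple of $dx\,E^{\frac d2-1}dE$. Since $\int_MV_j=0$, integration by parts in $E$ gives, for $k\in C_c^\infty(0,\infty)$,
\begin{align}\label{Flux}
\int dz\,V_j\,k(p)\,v_1=-\sum_lX_l\,\textup{Cov}_M(V_j,V_l)\int dz\,\Big(k'(p)+\big(\tfrac d2-1\big)\frac{k(p)}p\Big)v_0 .
\end{align}
This identity extends to $k(E)=E^{m-1}$ for $m\geq2$ by dominated convergence, using cutoffs $\zeta\rightarrow1$ for which $E\zeta'(E)$ is bounded and tends to zero pointwise.

\medskip
\noindent(iii). \textit{The moment equations.} For even $m$, define
$$\mathcal M_m(\tau)=h^{2m}\int d\pi\,\Tr[H_\omega^m\rho_{\tau T}].$$
Since $H_\omega^m-\Delta^m$ has order at most $2m-2$, the bounds~(\ref{Weyl}) and~(\ref{Apriori}) give
\begin{align}\label{Compare}
\mathcal M_m(\tau)=h^{2m}\Tr[\Delta^m\sigma_{\tau T}]+O(h^2)
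\end{align}
uniformly on $I$. Hence $\mathcal M_m$ converges weakly to $\mathbf m_m(\tau):=\int dz\,p^mv_0$, and $\mathbf m_0=1$.

Expand $H_\omega^m=\sum_\nu X^\nu P_\nu$ in monomials of the $X_j$. The commutator in~(\ref{Pillet}) again makes no contribution, so
$$\mathcal M_m'(\tau)=-\sum_{\nu\neq0}\q\big(X^\nu,\Tr[h^{2m-2}P_\nu w_\tau]\big).$$
The operator $h^{2m-2}P_\nu$ has principal symbol $mV_jp^{m-1}$ when $X^\nu=X_j$, and principal symbol zero when $|\nu|\geq2$. By~(\ref{Apriori}), $\mathcal M_m'$ is bounded in $L^2(I)$. Thus $\mathcal M_m\rightarrow\mathbf m_m$ uniformly on $I$. Passing to the limit and using~(\ref{Flux}), I obtain
$$\mathbf m_m'=D\,m\big(m-2+\tfrac d2\big)\,\mathbf m_{m-2},\qquad m\geq2 .$$
Theorem~\ref{Main} gives $0\leq\mathbf m_m(\tau)\leq C\tau^{\frac m2}$, which fixes the initial value $\mathbf m_m(0+)=0$. By induction,
$$\mathbf m_{2l}(\tau)=(4D\tau)^l\,\frac{\Gamma(\frac d4+l)}{\Gamma(\frac d4)}.$$
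The result follows from~(\ref{Compare}) at $\tau=1$.
\end{proof}

\appendix

\section{The equation for the conditioned density matrix}\label{AppPillet}

The operators $W(\omega)$ are uniformly bounded on every Sobolev space. The Dyson series therefore solves~(\ref{Model}) pathwise, with deterministic bounds $\|\psi_t\|_{H^m}\leq C_me^{C_mt}$. The projection $R_t=\alpha_t(|\psi_t\rangle\langle\psi_t|)$ satisfies
$$R_t=R_0-\ii\int_0^tdu\,\big[\alpha_u(W(\omega_u)),R_u\big].$$
If $Y$ is bounded and depends only on the path up to time $u\leq t$, the Markov property gives $\E[Y\,|\,\omega_t=\cdot\,]=e^{(t-u)Q^*}\E[Y\,|\,\omega_u=\cdot\,]$. Hence
$$\alpha_t(\rho_t)=R_0-\ii\int_0^tdu\,e^{(t-u)Q^*}\alpha_u\big([W,\rho_u]\big).$$
The source term is locally bounded in $\|\cdot\|_2$, even after multiplication on both sides by powers of $H$. The sector condition makes $e^{tQ^*}$ analytic. For an analytic semigroup on a Hilbert space, convolution with a source in $L^2_{\textup{loc}}$ lies in $H^1_{\textup{loc}}$ and in $L^2_{\textup{loc}}$ with values in the domain of the generator~\cite{deSimon}. Thus every $H^m\rho_tH^{m'}$ has this regularity, and~(\ref{Pillet}) holds for almost every $t$ with any such weights.

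\section{The control inequalities}\label{AppControl}

\begin{proof}[Proof of Lem.~\ref{Control}]
On $\T^d$, the Schr\"odinger equation with a continuous time-independent potential is observable from every nonempty open set in every positive time~\cite[Thm.~4]{AM}. This is~(\ref{Obs}) for the torus.

In the other cases, I begin with the estimate
\begin{align}\label{Resolvent}
\|f\|\leq C\|Bf\|+C\frac{\log E}{\sqrt E}\|(-\Delta-E)f\|,\qquad f\in H^2(M),\quad E\geq E_0 .
\end{align}
Put $h=E^{-\frac12}$. When every geodesic meets $\{\chi\neq0\}$, the estimate is classical (cf.~\cite{Lebeau,BZ}). Indeed, its failure would give unit vectors with $\|\chi f\|\rightarrow0$ and $\|(-h^2\Delta-1)f\|=o(h)$. A semi-classical measure of this sequence would be an invariant probability measure on $S^*M$ supported in $\{\chi=0\}$, which is impossible.

On a negatively curved surface,~\cite[Thm.~2]{DJN} states that for $c\in C_c^\infty(T^*M)$ with $c|_{S^*M}\not\equiv0$ and all small $h$,
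$$\|f\|\leq C\|\Op(c)f\|+C\frac{\log(1/h)}h\|(-h^2\Delta-1)f\| .$$
Choose $c$ supported away from the zero section, in the set where the principal symbol $b$ of $B$ is nonzero. Then $\Op(c)=\Op(c/b)B+O(h)$, and~(\ref{Resolvent}) follows.

After increasing $E_0$, the potential $V_0$ can be absorbed, giving
\begin{align}\label{Hautus}
\|f\|\leq C\|Bf\|+C\|(H-E)f\|
\end{align}
for $E\geq E_0$. For $E\leq E_0$, this inequality is immediate on the range of $1_{[E_0+1,\infty)}(H)$. When $B=\chi$, it holds for all $f$ and $E\leq E_0$ by compactness, since no eigenfunction of $H$ vanishes on a nonempty open set.

The last step follows~\cite{BZ}. Take a nonzero $\zeta\in C_c^\infty(0,1)$, and apply~(\ref{Hautus}) to the Fourier transform in $u$ of $\zeta(u/S)e^{-\ii uH}f$. Plancherel's theorem gives
$$S\|f\|^2\leq C\int_0^Sdu\,\|Be^{-\ii uH}f\|^2+CS^{-1}\|f\|^2,$$
which implies~(\ref{Obs}) for large $S$.
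\end{proof}

\section{Observable geodesics}

\begin{lemma}\label{Geometry}\text{ }
\begin{enumerate}
\item Condition (a) holds if $(V_1,\dots,V_n)$ is an immersion, or if $d=1$ and one of these functions is nonconstant. For $n=1$, it holds for an open dense set of $V_1\in C^\infty(M)$.
\item In case (b), a geodesic with direction $\xi$ is observable if $k\cdot\xi\neq0$ for all $k\in\Z^d\setminus\{0\}$.
\item In case (c), there is an observable geodesic.
\end{enumerate}
\end{lemma}

\begin{proof}\text{ }

\noindent Part (1): The statement for immersions is immediate. When $d=1$, each geodesic covers $M$ and a nonzero Jacobi field vanishes at most once, which gives the second statement.

The last statement is a transversality argument of the type in~\cite{Aeyels}. Let $\mathcal Z$ be the compact manifold of pairs consisting of a unit-speed geodesic and a Jacobi field with $|J(0)|^2+|J'(0)|^2=1$. Openness follows from the compactness of $\mathcal Z$. For density, let $N=\dim\mathcal Z+1$, and fix $N+1$ distinct positive times $r_i$ below the injectivity radius. The corresponding points on a geodesic are distinct, and $J$ vanishes at no more than one of them. The linear map
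$$F\mapsto\big(dF(J(r_i))\big)_i$$
therefore has rank at least $N$. By compactness, there is a finite-dimensional space $\mathcal F\subset C^\infty(M)$ on which it has rank at least $N$ at every point of $\mathcal Z$. Given $V_1$, the subset of $\mathcal Z\times\mathcal F$ on which all $d(V_1+F)(J(r_i))$ vanish lies locally in a submanifold of codimension $N>\dim\mathcal Z$. Its projection to $\mathcal F$ has measure zero. Thus $V_1+F$ satisfies (a) for almost every $F\in\mathcal F$.

\medskip
\noindent Part (2): The Jacobi fields have the form $e+re'$. Suppose that $(e+re')\cdot\nabla V_j(x+r\xi)=0$ for all $r$ and $j\geq1$. Every half-line $\{x+r\xi:r\geq r_0\}$ is dense in $\T^d$. Dividing by $r$ and letting $r\rightarrow\infty$ gives $e'\cdot\nabla V_j\equiv0$, so $e'=0$. Density then gives $e\cdot\nabla V_j\equiv0$, so $e=0$.

\medskip
\noindent Part (3): The geodesic flow is ergodic, so some orbit is dense in the unit tangent bundle in both time directions. Along it, write $J=(c+c'r)\mathbf t+y(r)\mathbf n$, where $\mathbf t,\mathbf n$ are the unit tangent and normal. Suppose that $dV_j(J)\equiv0$ for a nonconstant $V_j$. If $y\not\equiv0$, negative curvature forces $|y|$ to grow exponentially in at least one time direction. Then $dV_j(\mathbf n)\rightarrow0$ in that direction, and density gives $dV_j\equiv0$, a contradiction. Hence $y\equiv0$. If $(c,c')\neq0$, then $V_j$ is constant along a dense geodesic, which is also impossible. Thus $J=0$.
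\end{proof}

\end{document}
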